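# Bernstein's inequality and holonomic duality in natural characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bernstein's inequality for admissible mod $p$ representations of all semisimple $p$-adic Lie groups. For $\mathrm{SL}_n(F)$ it is the sharp statement that an infinite-dimensional representation has Gelfand–Kirillov dimension at least $(n-1)[F:\mathbb Q_p]$. Through the derived smooth duality of Schneider and Sorensen, this gives a vanishing theorem for higher smooth duals, and duality and finite length for holonomic representations. We also prove that every faithful prime ideal of the mod $p$ Iwasawa algebra of a uniform group is controlled by the centre.

## 1. Introduction

Let $k$ be a field of characteristic $p$, and let $F$ denote a finite extension of $\mathbb Q_p$. Let $\pi\ne0$ be an admissible smooth $k$-representation of a $p$-adic Lie group $G$, and $K\subset G$ a uniform open subgroup. Then
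$$\dim_k\pi^{K^{p^n}}\asymp p^{n\delta(\pi)},$$
where $\delta(\pi)$ is the Gelfand–Kirillov dimension, that is, the canonical dimension of the $k[[K]]$-module $\pi^\vee$ [EP]. The problem of Bernstein's inequality is to bound $\delta(\pi)$ from below when $G$ is semisimple and $\pi$ is infinite-dimensional.

Let $\mathfrak g\neq0$ be a semisimple $\mathbb Q_p$-Lie algebra. Each simple factor $\mathfrak g_i$ is absolutely simple over a finite extension $F_i$ of $\mathbb Q_p$. Let $h_i^\vee$ be its dual Coxeter number, so that $2h_i^\vee-2$ is the least dimension of a nonzero coadjoint orbit over $\overline{F_i}$. Put
$$r(\mathfrak g)=\min_i\,[F_i:\mathbb Q_p]\,(h_i^\vee-1).$$

### Previous results

- For Banach representations in characteristic zero, Ardakov–Wadsley [AW] and Ardakov–Johansson [AJ] proved the lower bound $\min_i(h_i^\vee-1)$.
- In characteristic $p$, Ardakov [A1] and Timmins [T] excluded $\delta=1$ for most split groups. To my knowledge, no general lower bound greater than $2$ was known for any group.
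- For $\mathrm{GL}_2(F)$ and quaternion units with $p>2$, Zhao [Z], building on Sorgdrager [So], proved $\delta=[F:\mathbb Q_p]$ for infinite-dimensional representations with a central character satisfying a Casimir annihilation condition. Dotto–Le–Le Hung–Morra [DLLM] deduced finite length for $\mathrm{GL}_2(F)$ under that condition. The unconditional lower bound for $\mathrm{GL}_2(F)$ is suggested in [Z, §1].

### New results

There is no restriction on $p$, on ramification, or on the form of the group.

**Theorem A.** *Let $G$ be a $p$-adic Lie group with semisimple Lie algebra $\mathfrak g\neq 0$. Every infinite-dimensional admissible smooth $k$-representation $\pi$ of $G$ satisfies*
$$\delta(\pi)\ge r(\mathfrak g).$$
*The same holds for admissible Banach representations over finite extensions of $\mathbb Q_p$.*

For $\mathrm{SL}_n(F)$ the bound is $(n-1)[F:\mathbb Q_p]$, and $C^\infty(\mathbb P^{n-1}(F),k)$ attains it. The factor $[F_i:\mathbb Q_p]$ also improves the known bound in characteristic zero.

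Let $\mathbb D=R\underline{\mathrm{Hom}}(-,k)$ be the duality of [SS]. Its cohomology functors $S^j=h^j\mathbb D$ are Kohlhaase's higher smooth duals [Ko].

**Theorem B.** *Let $G=\mathbf G(F)$, with $\mathbf G$ connected reductive and not a torus, and put $r=r(\operatorname{Lie}\mathbf G^{\rm der}(F))$. Let $\mathrm{Adm}_\zeta$ be the category of admissible smooth representations with central character $\zeta$. Let $\mathrm{Hol}_\zeta$ be the subcategory of holonomic ones, meaning those with $\delta\le r$.*

1. *For $\pi\in\mathrm{Adm}_\zeta$ and $j<r$, the representation $S^j\pi$ is finite-dimensional.*
2. *Modulo finite-dimensional representations, $S^r$ is an exact anti-equivalence $\mathrm{Hol}_\zeta\to\mathrm{Hol}_{\zeta^{-1}}$ with $S^rS^r\cong\mathrm{id}$, and every holonomic object has finite length.*
3. *If $\mathbf G^{\rm der}$ has no anisotropic factor, every holonomic representation has finite length.*
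4. *Suppose that no nonzero finite-dimensional smooth representation has central character $\zeta$. Then every $\pi\in\mathrm{Adm}_\zeta$ satisfies*
$$S^j\pi=0\quad(j<r),\qquad H^i(U,\pi)=0\quad(i>\dim_{\mathbb Q_p} G-r)$$
*for every torsion-free open pro-$p$ subgroup $U$. Holonomic representations are Cohen–Macaulay, and $S^r:\mathrm{Hol}_\zeta\to\mathrm{Hol}_{\zeta^{-1}}$ is itself an exact anti-equivalence.*

The hypothesis of (4) holds for $\mathrm{GL}_n(F)$ whenever $\zeta$ is nontrivial on $\mu_n(F)$. The principle that representations of minimal dimension have finite length is due to Timmins [T]. The minimal dimension itself was not known in general.

The method also settles a second problem. A prime ideal $P\subset k[[K]]$ is *faithful* if $K\cap(1+P)=1$.

**Theorem C.** *Let $K$ be any uniform pro-$p$ group, with centre $Z$. Every faithful prime ideal $P$ of $k[[K]]$ satisfies*
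$$P=(P\cap k[[Z]])\,k[[K]].$$
*If $\operatorname{Lie}K$ is simple, then every nonzero two-sided ideal of $k[[K]]$, or of $\mathbb Z_p[[K]][1/p]$, has finite codimension.*

These questions go back to Ardakov–Brown [AB, §6]; see also [A2, §1.4]. The first assertion was known for nilpotent groups [A2], for abelian-by-procyclic groups [J1], and for open uniform subgroups of $\mathrm{SL}_2(\mathbb Z_p)$ [AWZ]. After inverting $p$, the second was known for certain split groups; see [M].

### Method

The idea taken from [SS] is that admissible representations are reflexive for derived smooth duality. This turns a gap in the possible dimensions into a vanishing theorem, and it exchanges ascending and descending chains.

The gap needs a new argument. As in Clifford theory, we use the abelian normal subgroup $K^{p^n}/K^{p^{2n}}$ of $K/K^{p^{2n}}$. It has no nontrivial $k$-valued characters. We replace them by characters of the Lie lattice with values in a valued field, and separate their conjugates by polynomial interpolation.

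The interpolation uses the period $\log[z]$ of Fontaine and Fargues–Fontaine [FF]. Lemma 4.1 is modelled on proofs of the Briançon–Skoda theorem by blowing up. Section 6 uses Ardakov's noncommutative valuation, together with a separation of scales like that in Chai's rigidity theorem for formal groups.

## 2. Conventions

Let $K$ be uniform, with Lie lattice $L=\bigoplus_{i=1}^d\mathbb Z_pX_i$, and put $K_n=K^{p^n}=\exp(p^nL)$. Let $\Lambda=k[[K]]$, with maximal ideal $\mathfrak m$, and let $\mathfrak a_n=\ker(\Lambda\to k[K/K_n])$. We use the following standard facts [DDMS]:
$$[K_j,K_n]\subset K_{j+n},\qquad \mathfrak m^{dp^n}\subset\mathfrak a_n=\sum_i(\exp(p^nX_i)-1)\Lambda\subset\mathfrak m^{p^n}.\tag{2.1}$$
By the Campbell–Hausdorff formula,
$$L\longrightarrow K_n/K_{2n},\qquad X\longmapsto\exp(p^nX)\tag{2.2}$$
is a $K$-equivariant group homomorphism.

In §§3–4, $\mathfrak g=L[1/p]$ is semisimple and $r=r(\mathfrak g)$. Let
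$$A=k[[L]]=k[[Y_1,\dots,Y_d]]$$
be the completed group ring of the additive group $L$. We write $\langle X\rangle\in A$ for the group element $X$, and take $Y_i=\langle X_i\rangle-1$.

A **point** consists of the following data:

- a complete algebraically closed field $C\supset k$ with valuation $v$, value group $\mathbb Q$, valuation ring $\mathcal O$ and maximal ideal $\mathfrak n$;
- a local $k$-algebra homomorphism $y:A\to\mathcal O$ with $\min_iv(y(Y_i))=1$.

We fix $t\in C$ with $v(t)=1$. For $g\in K$, the map $y_g=y\circ\operatorname{Ad}(g)$ is again a point. For $f\in C[Y]$, we write $f(y)$ for its value at $(y(Y_i))_i$.

## 3. Interpolation on a coadjoint orbit

**Proposition 3.1.** *For every $\varepsilon>0$ there is $c_\varepsilon>0$, depending only on $K$ and $\varepsilon$, with the following property. Let $y$ be a point and $h\ge0$ an integer. Put*
$$M=p^{2rh},\qquad E_h=\lceil c_\varepsilon p^{(1+\varepsilon)h}\rceil.$$
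*Then there are $g_1,\dots,g_M\in K$ and $P_1,\dots,P_M\in\mathcal O[Y]$ with $P_a(y_{g_b})=\delta_{ab}\,t^{E_h}$.*

All constants in this section are independent of $y$ and $C$.

### 3.1. Periods

Put $\sigma=\sqrt2$ and $R=W(\mathcal O)[1/p,1/[t]]\subset W(C)[1/p]$. The Gauss valuation
$$w\Big(\sum_{i\gg-\infty}p^i[x_i]\Big)=\min_i\,\big(v(x_i)+i\sigma\big)$$
on $R$ is multiplicative [FF, §1.4]. Since $\sigma$ is irrational, each nonzero element has a unique dominant term, and that term is a unit of $R$. The completion $\mathbb B$ of $R$ is therefore a field, with value group $\mathbb Q+\mathbb Z\sigma$. Write $\mathbb B^\circ$ for its valuation ring.

On $W(\mathcal O)[1/p]$, the Frobenius $\varphi$ satisfies
$$w(\varphi x)\ge w(x).\tag{3.1}$$
Hence $\varphi$ and (3.1) extend to the closure $\mathbb B^+$ of this subring in $\mathbb B$.

Let $z\in1+t\mathcal O$. Since $[z]-1\equiv[z-1]\pmod{pW(\mathcal O)}$, we have $w([z]-1)\ge1$, with equality if $v(z-1)=1$. The numbers $m-\sigma v_p(m)$, for $m\geq1$, are positive and distinct, and tend to infinity. So $\log[z]$ converges in $\mathbb B^+$ and has $w\ge0$. If $v(z-1)=1$, then also $w(\log[z])\le1$.

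Define
$$\ell(X)=\log[y\langle X\rangle]\qquad(X\in L).$$
This map is additive and bounded, so it extends to a $\mathbb Q_p$-linear map $\mathfrak g\to\mathbb B^+$. It satisfies
$$\varphi\circ\ell=p\ell,\qquad 0\le\min_iw(\ell(X_i))\le1.\tag{3.2}$$

**Lemma 3.2.** *There is an integer $b\ge0$, depending only on $K$, such that the matrix $(\ell([X_j,X_i]))_{i,j}$ has an invertible $2r\times2r$ submatrix $\Gamma$ for which $p^b\Gamma^{-1}$ has entries in $\mathbb B^\circ$.*

*Proof.* Let $\Xi$ be the finite set of components of the $X_i$ in the simple factors of $\mathfrak g$. By (3.2), some $X\in\Xi$ has $w(\ell(X))\le1$. Suppose $X$ lies in a factor that is absolutely simple over $F$. Over $\overline{\mathbb B}$, this factor splits into simple summands indexed by the embeddings $\tau:F\to\overline{\mathbb B}$ over $\mathbb Q_p$. Write $X=\sum_\tau X_\tau$ accordingly, and extend $\ell$ linearly.

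Let $e$ and $f$ be the ramification index and residue degree of $F$. We claim that
$$w(\ell(X_\tau))\le1+f\sigma\quad\text{for every }\tau.\tag{3.3}$$

Choose a uniformizer $\varpi$ and a primitive $(p^f-1)$-th root of unity $\xi$ in $F$. The elements $\varpi^i\xi^j$, for $0\le i<e$ and $0\le j<f$, form a $\mathbb Z_p$-basis of $\mathcal O_F$. Let $a_{ij}$ be the trace-dual basis. The root of unity $\omega=\tau(\xi)$ is a Teichmüller element of $W(\mathcal O)$, and
$$\ell(X_\tau)=\sum_i\tau(\varpi)^i\beta_i(\omega),\qquad \beta_i(\omega)=\sum_j\omega^j\ell(a_{ij}X)\in\mathbb B^+.$$
The numbers $i\sigma/e$ are distinct modulo $w(\mathbb B^\times)$. Therefore
$$w(\ell(X_\tau))=\min_i\big(w(\beta_i(\omega))+i\sigma/e\big).$$

By (3.2), $\varphi\beta_i(\omega)=p\beta_i(\omega^p)$. So (3.1) gives $w(\beta_i(\omega))\le\sigma+w(\beta_i(\omega^p))$. Iterating,
$$w(\beta_i(\omega))\le(f-1)\sigma+\min_{0\le u<f}w\big(\beta_i(\omega^{p^u})\big)=(f-1)\sigma+\min_jw(\ell(a_{ij}X)).$$
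The equality holds because the Vandermonde matrix of the $\omega^{p^u}$ is invertible over $W(\overline{\mathbb F}_p)$. Finally $1\in\sum\mathbb Z_pa_{ij}$, so $\min_{i,j}w(\ell(a_{ij}X))\le1$. This proves (3.3).

Consider the polynomial $N_X(\lambda)=\prod_\tau\lambda(X_\tau)$ on $\mathfrak g^*$, which is defined over $\mathbb Q_p$. If $N_X(\lambda)\ne0$, then $\lambda$ is nonzero on each of the $[F:\mathbb Q_p]$ summands. The form $\lambda([\cdot,\cdot])$ then has rank at least $2r$. By the Nullstellensatz, a power of $N_X$ lies in the ideal of $\mathbb Q_p[\mathfrak g^*]$ generated by the $2r\times2r$ minors of this form.

Fix such an identity for each $X\in\Xi$ and evaluate it at $\ell$. By (3.2) and (3.3), some minor has valuation bounded above by a constant depending only on $K$. Cramer's rule finishes the proof. ∎

### 3.2. Proof of Proposition 3.1

Let $I$ and $J$ index the rows and columns of $\Gamma$. Fix a rational number $\eta$ with $0<2\eta<\min(1,\varepsilon)$. Fix an integer $\kappa\ge1$ such that
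$$(\kappa-b)\sigma+m\eta-\sigma v_p(m)\ge0\qquad\text{for all }m\ge1.\tag{3.4}$$
Put $s=\kappa+b+1$. For $x\in\mathbb Z_p^J$ and $i\in I$, define
$$g(x)=\exp\Big(p^s\sum_{j\in J}x_jX_j\Big),\qquad U_i(x)=p^{-s}\big(\operatorname{Ad}(g(x))X_i-X_i\big)\in L,$$
$$z_i(x)=y\langle U_i(x)\rangle,\qquad T_i(x)=[z_i(x)]-1.$$
Then $w(T_i(x))\ge1$, and
$$z_i(x)^{p^s}=y_{g(x)}(1+Y_i)/y(1+Y_i).\tag{3.5}$$

**Step 1: recover $x$ from $T(x)$.** Put $u(x)=(\log[z_i(x)])_{i\in I}=(\ell(U_i(x)))_{i\in I}$. Expand $\operatorname{Ad}\circ\exp=\exp\circ\operatorname{ad}$ and use $v_p(m!)\le m-1$. This gives
$$u(x)=\Gamma x+\sum_{m\ge2}p^{(s-1)(m-1)}H_m(x),$$
where $H_m$ is homogeneous of degree $m$ with coefficients in $\mathbb B^\circ$. Thus
$$p^\kappa\Gamma^{-1}u(x)=\Theta(p^\kappa x),\qquad \Theta(x')=x'+\sum_{m\ge2}p^{b(m-1)}\Gamma^{-1}H_m(x').$$
The series $\Theta$ has coefficients in $\mathbb B^\circ$ and is tangent to the identity. So it has a compositional inverse $\Psi$ over $\mathbb B^\circ$.

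Choose $\lambda\in\mathbb B$ with $w(\lambda)=\eta$. By (3.4), the series $p^\kappa\Gamma^{-1}(\log(1+\lambda T'_i))_i$ has coefficients in $\mathbb B^\circ$ and no constant term. Compose it with $\Psi$ and evaluate at $T'=T(x)/\lambda$, which lies in the open unit polydisc. For each $j\in J$ we obtain
$$x_j=\sum_\alpha b_\alpha T(x)^\alpha,\qquad w(b_\alpha)\ge-\kappa\sigma-\eta|\alpha|,\tag{3.6}$$
with coefficients $b_\alpha\in\mathbb B$ independent of $x$.

**Step 2: recover the digits of $x$.** Let $x_{j,n}\in\mathbb F_p$ be the $n$-th Witt coordinate of $x_j\in W(\mathbb F_p)$. We construct $f_{j,n}\in C[Y]$, with coefficients of valuation at least $-c_1p^{(1+\varepsilon)n}$, such that
$$f_{j,n}(y_{g(x)})\in x_{j,n}+\mathfrak n\qquad\text{for all }x\in\mathbb Z_p^J.\tag{3.7}$$

In (3.6), the terms with $|\alpha|>2\sigma(n+\kappa)$ have valuation greater than $n\sigma$. The remaining coefficients satisfy $w(b_\alpha)\ge-m\sigma$, where now
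$$m=\kappa+\lceil2\eta(n+\kappa)\rceil.$$
Put $N=n+m$. Multiply by $p^m$ and approximate these finitely many coefficients by elements of $R$. We get a polynomial $Q=\sum c_\alpha T^\alpha\in R[T]$ with
$$w(c_\alpha)\ge0,\qquad w\big(Q(T(x))-p^mx_j\big)>N\sigma\quad\text{for all }x.$$

Write $c_\alpha=\sum_ip^i[c_{\alpha,i}]$, so that $v(c_{\alpha,i})\ge-i\sigma$. Set
$$Q^+=\sum_\alpha\sum_{i=0}^Np^i[c_{\alpha,i}]\,T^\alpha\in W(C)[T].$$
Consider the $W(\mathcal O)$-module $W(\mathfrak n)[1/p]+p^{N+1}W(C)$. It contains every element of $R$ with $w>N\sigma$. It also contains the coefficients of $Q-Q^+$, because $c_{\alpha,i}\in\mathfrak n$ for $i<0$. Since $W(\mathfrak n)[1/p]\cap W(C)=W(\mathfrak n)$, we conclude that
$$Q^+(T(x))\in p^mx_j+W(\mathfrak n)+p^{N+1}W(C).\tag{3.8}$$

Let $Z_i$, for $i\in I$, be variables. Let $q\in C[Z]$ be the $N$-th Witt coordinate of
$$Q^+\big(([Z_i]-1)_i\big)\in W(C[Z]).$$
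Functoriality of Witt vectors and (3.8) give $q(z(x))\in x_{j,n}+\mathfrak n$. Moreover $[t^{2N}]Q^+$ has coefficients in $W(\mathcal O)$, so $t^{2Np^N}q\in\mathcal O[Z]$.

The polynomial $q^{p^s}$ involves only the $Z_i^{p^s}$. Define $f_{j,n}$ by substituting $(1+Y_i)/y(1+Y_i)$ for $Z_i^{p^s}$ in it. Then (3.5) gives (3.7). The coefficients of $f_{j,n}$ have valuation at least $-2Np^{N+s}$. Since $N\le(1+2\eta)n+O(1)$ and $2\eta<\varepsilon$, this is the required bound.

**Step 3: interpolate.** For $a\in\{0,\dots,p^h-1\}^J$, put
$$P'_a=\prod_{j\in J}\prod_{n<h}\big(1-(f_{j,n}-a_{j,n})^{p-1}\big).$$
There are $p^{2rh}$ such polynomials. Their coefficients have valuation at least
$$-2r(p-1)c_1\sum_{n<h}p^{(1+\varepsilon)n},$$
which is at least $-E_h$ for a suitable $c_\varepsilon$. By (3.7), the matrix $(P'_a(y_{g(a')}))_{a,a'}$ has entries in $\mathcal O$ and is the identity modulo $\mathfrak n$. Apply its inverse to the vector $(P'_a)_a$ and multiply by $t^{E_h}$. This gives the $P_a$. ∎

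## 4. Proof of Theorem A

For a finite-dimensional $A$-module $V$ and a point $y$, put
$$\mathcal T_y(V)=\bigoplus_i\operatorname{Tor}^A_i(V,\mathcal O),$$
where $A$ acts on $\mathcal O$ through $y$.

**Lemma 4.1.** *Let $N\geq1$. If $Y_i^{(d+1)N}V\ne0$ for some $i$, then $t^N\mathcal T_y(V)\ne0$ for some point $y$.*

*Proof.* Suppose not. Then $a=Y_i^N$ kills every $\mathcal T_y(V)$. Let $F_\bullet$ be a finite free resolution of $V$. Let $\mathcal X\to\operatorname{Spec}A$ be the normalized blow-up of the product of all nonzero determinantal ideals of its differentials. Since $A$ is excellent, this map is proper and birational.

We claim that $a$ kills the homology sheaves of $F_\bullet\otimes\mathcal O_{\mathcal X}$.

First consider a codimension-one local ring $\mathcal O'$ of $\mathcal X$. If $A\to\mathcal O'$ is not local, then $F_\bullet\otimes\mathcal O'$ is exact. Otherwise, pass to a completed algebraic closure of $\operatorname{Frac}\mathcal O'$ and rescale the valuation. This gives a point for which $\mathcal O'\to\mathcal O$ is faithfully flat. In both cases, $a$ kills the homology over $\mathcal O'$.

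Now consider any local ring $\mathcal O_{\mathcal X,x}$. A matrix over a local domain whose determinantal ideals are all principal can be diagonalized: choose an entry generating the ideal of entries, clear its row and column, and induct. Our complex is generically exact, so each homology module is the torsion submodule of the cokernel of a differential. It is therefore a sum of modules $\mathcal O_{\mathcal X,x}/(u)$ with $u\ne0$. Each $a/u$ is regular in codimension one, hence regular by normality. This proves the claim.

Since $\dim\mathcal X\le d$, the hypercohomology spectral sequence shows that $a^{d+1}$ kills the cohomology of $F_\bullet\otimes_AR\Gamma(\mathcal X,\mathcal O_{\mathcal X})$.

Regular rings of characteristic $p$ are derived splinters, by Hochster's direct summand theorem and [Bh, Theorem 1.4]. This means that $A\to R\Gamma(\mathcal X,\mathcal O_{\mathcal X})$ splits in $D(A)$ for every proper surjection $\mathcal X\to\operatorname{Spec}A$. Hence $a^{d+1}V=0$, a contradiction. ∎

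**Lemma 4.2.** *Let $y_1,\dots,y_M$ be points with values in $\mathcal O$. Suppose that $P_a\in\mathcal O[Y]$ satisfy $P_a(y_b)=\delta_{ab}\theta$, and that $\theta^{2d}\mathcal T_{y_a}(V)\ne0$ for all $a$. Then $M\le2^d\dim_kV$.*

*Proof.* Put $S=\mathcal O[Y]$ and $V_{\mathcal O}=V\otimes_k\mathcal O$. Let $\mathfrak p_b\subset S$ be generated by the $Y_j-y_b(Y_j)$. Let $\mathcal K_b$ be the Koszul complex on these generators, which resolves $S/\mathfrak p_b$. Both $A$ and $S$ are flat over $k[Y]$, so
$$\mathcal T_{y_b}(V)=H_*(\mathcal K_b\otimes_SV_{\mathcal O}).$$

Let $\mathcal K$ be the Koszul complex on the $d$ elements
$$u_j=\sum_aP_a^2\,\big(Y_j-y_a(Y_j)\big).$$
For each $b$ we can write $u=B_b\cdot(Y-y_b(Y))$, with a matrix $B_b\equiv\theta^2\,\mathrm{Id}\pmod{\mathfrak p_b}$. The exterior powers of $B_b$ give a map $\mathcal K\to\mathcal K_b$ that is the identity in degree zero. Self-duality of Koszul complexes gives a map $\mathcal K_b\to\mathcal K$ that is $\det B_b$ in degree zero.

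In $D(S)$, the composite $\mathcal K_b\to\mathcal K\to\mathcal K_a$ is a module map $S/\mathfrak p_b\to S/\mathfrak p_a$. It is $\theta^{2d}$ if $a=b$. It is zero if $a\ne b$, because $S/\mathfrak p_a$ is a domain and $P_a\in\mathfrak p_b\setminus\mathfrak p_a$.

Thus multiplication by $\theta^{2d}$ on $\bigoplus_a\mathcal T_{y_a}(V)$ factors through $H_*(\mathcal K\otimes_SV_{\mathcal O})$. It follows that a direct sum of $M$ nonzero cyclic modules is a subquotient of $\mathcal O^{2^d\dim V}$. Over a valuation ring, a finitely generated subquotient of $\mathcal O^n$ is generated by $n$ elements. The bound follows. ∎

We now prove a statement about the finite groups $K/K_m$.

**Theorem 4.3.** *For every $\varepsilon>0$ there is $c>0$, depending only on $K$ and $\varepsilon$, with the following property. If $V$ is a finite-dimensional $k$-representation of $K/K_m$ on which $K_{m-1}$ acts nontrivially, then*
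$$\dim_kV\ge c\,p^{mr/(1+\varepsilon)}.$$

*Proof.* We may assume that $m$ is large. Put $n=\lceil m/2\rceil$. By (2.2), letting $\langle X\rangle$ act as $\exp(p^nX)$ makes $V$ an $A$-module. The action of $g\in K$ identifies this module with its twist by $\operatorname{Ad}(g)$. Hence $\mathcal T_{y_g}(V)\cong\mathcal T_y(V)$ as $\mathcal O$-modules, for every point $y$.

Some $\exp(p^{m-1}X_i)$ acts nontrivially. So $Y_i^qV\ne0$, where $q=p^{m-1-n}\ge p^{(m-3)/2}$. Choose the largest $h$ with $2d(d+1)E_h\le q$. Then $p^h\ge c'q^{1/(1+\varepsilon)}$ for a constant $c'>0$.

Lemma 4.1 gives a point $y$ with $t^{2dE_h}\mathcal T_y(V)\ne0$. Apply Proposition 3.1 to $y$, and then Lemma 4.2 with $\theta=t^{E_h}$. We obtain
$$\dim_kV\ge2^{-d}p^{2rh}\ge c\,p^{mr/(1+\varepsilon)}.\qquad∎$$

*Proof of Theorem A.* Choose a uniform open subgroup $K\subset G$. Since $\pi$ is admissible and infinite-dimensional, $\pi^{K_m}\ne\pi^{K_{m-1}}$ for infinitely many $m$. Applying Theorem 4.3 to these spaces $\pi^{K_m}$ gives $\delta(\pi)\ge r/(1+\varepsilon)$. Now let $\varepsilon\to0$.

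For an admissible Banach representation, reduce a $K$-stable unit ball modulo a uniformizer. The reduction is admissible and has the same canonical dimension. It is infinite-dimensional if the Banach space is, so the smooth case applies. ∎

## 5. Duality: proof of Theorem B

Put $d_G=\dim_{\mathbb Q_p}G$. We use three known results.

**(D1)** The functor $\mathbb D$ preserves bounded complexes with admissible cohomology, and $\mathrm{id}\cong\mathbb D\mathbb D$ on them [SS, Lemma 3.3 and Proposition 3.4].

**(D2)** For $U$ torsion-free open pro-$p$, there is a spectral sequence [SS, Proposition 2.7]
$$H^a(U,S^j\pi)\Longrightarrow H^{d_G-a-j}(U,\pi)^\vee.$$

**(D3)** For $\pi$ admissible and $U$ uniform open, $(S^j\pi)^\vee\cong\operatorname{Ext}^{d_G-j}_{k[[U]]}(\pi^\vee,k[[U]])$. By Auslander regularity, $\delta(S^j\pi)\le j$, and $S^j\pi=0$ for $j>\delta(\pi)$ [Ko, §3].

*Proof of (1).* Put $G'=\mathbf G^{\rm der}(F)$. A suitable open subgroup of $G$ is the product of a uniform open subgroup of $G'$ and a central uniform subgroup of $\ker\zeta$. So restriction from $\mathrm{Adm}_\zeta$ to $G'$ preserves admissibility and $\delta$. Theorem A therefore applies to $\mathrm{Adm}_\zeta$, for every $\zeta$.

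A central element acts on an injective resolution of $k$ by a map homotopic to the identity. Hence $S^j\pi\in\mathrm{Adm}_{\zeta^{-1}}$. For $j<r$, (D3) and Theorem A show that $S^j\pi$ is finite-dimensional.

*Proof of (2).* By (D3), $S^r$ preserves holonomicity and kills finite-dimensional representations. A short exact sequence $0\to\pi'\to\pi\to\pi''\to0$ in $\mathrm{Hol}_\zeta$ gives an exact sequence
$$S^{r-1}\pi'\to S^r\pi''\to S^r\pi\to S^r\pi'\to0.$$
So $S^r$ is exact modulo finite-dimensional representations, by (1).

Apply $\mathbb D$ to the triangle $\tau_{<r}\mathbb D\pi\to\mathbb D\pi\to(S^r\pi)[-r]$. By (D1), the result is a triangle
$$\mathbb D(S^r\pi)[r]\longrightarrow\pi\longrightarrow\mathbb D(\tau_{<r}\mathbb D\pi).$$
Its last term has finite-dimensional cohomology, by (1) and (D3). Taking $h^0$ gives a natural map $S^rS^r\pi\to\pi$ with finite-dimensional kernel and cokernel. This proves the anti-equivalence.

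Admissible representations are artinian, because their Pontryagin duals are noetherian. They remain artinian in the quotient category. The anti-equivalence makes holonomic objects noetherian there as well, so they have finite length.

*Proof of (3).* It remains to prove the ascending chain condition; compare [T]. Let $G^+$ be generated by the $F$-points of the unipotent radicals of the parabolic $F$-subgroups. Under our hypothesis their Lie algebras span $\operatorname{Lie}G'$, so $G^+\ker\zeta$ is open in $G$. Each such radical is contracted by conjugation by an element of $G$. So $G^+$ lies in every open normal subgroup, and acts trivially on every finite-dimensional smooth representation.

Let $\pi_1\subset\pi_2\subset\cdots$ be a chain in a holonomic representation. By (2), there is $n_0$ such that $\pi_n/\pi_{n_0}$ is finite-dimensional for all $n\ge n_0$. The union of these quotients is admissible and is fixed by the open subgroup $G^+\ker\zeta$. It is therefore finite-dimensional, and the chain stabilizes.

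*Proof of (4).* Taking contragredients shows that the hypothesis also holds for $\zeta^{-1}$. So all the finite-dimensional error terms in (1) and (2) vanish. In particular, $\mathbb D\pi=(S^r\pi)[-r]$ for holonomic $\pi$. By (D3), this says that $\pi^\vee$ is Cohen–Macaulay. The vanishing of $H^i(U,\pi)$ follows from (D2). ∎

## 6. Prime ideals: proof of Theorem C

In this section $K\ne1$ is any uniform group and $P\subset\Lambda$ is a faithful prime. Then $\Lambda/P$ is infinite-dimensional. Let $Q$ be its Goldie quotient ring.

We use Ardakov's valuation theorem [A2, Theorem C and §3], in the form recalled in [J2, §2.2]:

> There are a complete discretely valued division ring $(D,v)$ and an embedding $Q\subset M_m(D)$ such that the resulting map $\rho:\Lambda\to M_m(D)$ is continuous and $v(\rho(\Lambda))\ge0$.

Here $v$ of a matrix is the minimum of the valuations of its entries. Fix $j_0$ with $v(\rho(\mathfrak m^{j_0}))\ge1$, and put $\gamma_j=e^{-p^j/j_0}$.

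### 6.1. A commutative limit

Fix a nonprincipal ultrafilter on $\mathbb N$. For a sequence $x=(x_n)$ in $D$, let $\|x\|$ be the ultralimit of $e^{-v(x_n)/p^n}$. The sequences of finite norm, modulo those of norm zero, form a valued division ring $\mathbf D$. The same construction applied to $M_m(D)$ gives $M_m(\mathbf D)$ with the maximum norm.

We identify elements of $M_m(D)$ with constant sequences. These have norm at most $1$. By (2.1), a sequence with $x_n\in\rho(\mathfrak a_{n+j})$ has norm at most $\gamma_j$, and a sequence with $x_n\in\rho(\mathfrak a_{2n})$ has norm zero. So by (2.2),
$$\chi(X)=\big(\rho(\exp p^nX)\big)_n$$
defines a group homomorphism $\chi:L\to\mathrm{GL}_m(\mathbf D)$. It satisfies
$$\rho(g)\chi(X)\rho(g)^{-1}=\chi(\operatorname{Ad}(g)X),\qquad\|\chi(p^jX)-1\|\le\gamma_j.\tag{6.1}$$
Let $B$ be the commutative ring generated by $\chi(L)$. Its elements have norm at most $1$.

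**Lemma 6.1.** *For $X\ne0$, the matrix $\chi(X)-1$ is invertible.*

*Proof.* By Fitting's lemma, $\mathbf D^m$ is a direct sum of nonzero $B$-stable subspaces $E_i$, on each of which every element of $B$ is nilpotent or invertible. Put
$$L_i=\{X:\chi(X)-1\text{ is nilpotent on }E_i\}=\{X:\chi(p^mX)=1\text{ on }E_i\}.$$
This is a closed saturated subgroup of $L$.

The union of the $L_i$ is the set of $X$ for which $\chi(X)-1$ is singular, so it is $K$-stable. Thus $K$ permutes the maximal members among the subspaces $L_i[1/p]$. Each maximal member has open stabilizer, so it is a Lie ideal.

Suppose that a maximal member, say $L_1$, is nonzero, and let $X'_1,\dots,X'_u$ be a basis of it. Then $H=\exp L_1$ is a nontrivial closed normal uniform subgroup. Let $\mathfrak m_H$ be the maximal ideal of $k[[H]]$. Since $P$ is faithful, the two-sided ideal $\mathfrak m_H\Lambda$ has nonzero image in the prime noetherian ring $\Lambda/P$. It therefore contains an element $x$ that is regular modulo $P$, so that $\rho(x)$ is invertible.

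By (2.1) for $H$,
$$x^{dp^{n+m}}\in\mathfrak m_H^{dp^{n+m}}\Lambda\subset\sum_i\big(\exp(p^{n+m}X'_i)-1\big)\Lambda.$$
Apply $\rho$ and multiply on the right by $\rho(x)^{-dp^{n+m}}$, which is a sequence of finite norm. We obtain
$$1=\sum_i\big(\chi(p^mX'_i)-1\big)\xi_i,\qquad\xi_i\in M_m(\mathbf D).$$
But every $\chi(p^mX'_i)-1$ has image in $\bigoplus_{j\ne1}E_j$. This is a contradiction. ∎

### 6.2. A multiplicative seminorm

A *seminorm* on $B$ is ultrametric and submultiplicative, and takes the value $1$ at $1$. A *relation* for a seminorm $\nu$ is an assertion
$$\nu(bc)\le\max_{1\le i\le u}\lambda_i\,\nu(be_i)\quad\text{for all }b\in B,$$
where $c,e_i\in B$ and the real numbers $\lambda_i>0$ are fixed. The next proof adapts Berkovich's proof that the spectrum is nonempty [Be, Theorem 1.2.1].

**Lemma 6.2.** *There is a multiplicative seminorm $|\cdot|\le\|\cdot\|$ on $B$ that satisfies every relation satisfied by $\|\cdot\|$.*

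*Proof.* Consider the seminorms bounded by $\|\cdot\|$ that satisfy all its relations. This set is closed under infima of chains, so it has a minimal element $\nu$.

Iterating a relation gives
$$\nu((bc)^n)\le\max_{|\alpha|=n}\prod_i\lambda_i^{\alpha_i}\,\nu\big((be_i)^{\alpha_i}\big).$$
Let $\nu_{\rm sp}(x)=\lim\nu(x^n)^{1/n}$ be the spectral seminorm. For every $\epsilon>0$ we have $\nu(x^a)=O((\nu_{\rm sp}(x)+\epsilon)^a)$. Taking $n$-th roots above shows that $\nu_{\rm sp}$ satisfies the same relation. So $\nu=\nu_{\rm sp}$ by minimality.

If $\nu(a)\ne0$, put $\nu_a(x)=\lim_n\nu(xa^n)/\nu(a)^n$. This is a seminorm bounded by $\nu$, and it satisfies the same relations. Hence $\nu_a=\nu$. Since $\nu_a(ax)=\nu(a)\nu_a(x)$, the seminorm $\nu$ is multiplicative. ∎

For $X\ne0$, Lemma 6.1 gives the relation
$$\|b\|\le\|(\chi(X)-1)^{-1}\|\cdot\|b(\chi(X)-1)\|.$$
Hence $|\chi(X)-1|\ne0$.

Let $\mathcal A$ be the $B$-algebra of functions $K\to B$ spanned by the functions $g\mapsto\chi(\operatorname{Ad}(g)X)$ for $X\in L$. View them as functions with values in the valued field $\operatorname{Frac}(B/\ker|\cdot|)$. They are continuous by (6.1). They separate the points of $K/Z$, because $Z=\ker\operatorname{Ad}$.

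Kaplansky's theorem [Ka] states that, over a nonarchimedean valued field, a unital algebra of continuous functions separating the points of a profinite space is uniformly dense in the space of all continuous functions. Clearing denominators gives the following statement.

$(*)$ *Given finitely many locally constant functions $\phi_i:K/Z\to\mathbb F_p$, there are $c\in B$ and $G_i\in\mathcal A$ such that $|G_i(g)-c\phi_i(g)|<|c|$ for all $i$ and all $g\in K$.*

### 6.3. The control theorem

Let $U\supset Z$ be an open normal subgroup of $K$. The ring $\Lambda$ is graded by $K/U$. We claim that $P$ is a graded ideal, so that $P=(P\cap k[[U]])\Lambda$.

Suppose not. The homogeneous components of elements of $P$ span a two-sided ideal strictly larger than $P$. This ideal contains an element $u$ that is regular modulo $P$, so $\rho(u)$ is invertible. Regard elements of $\Lambda$ as measures on $K$. Then $u$ is a finite sum
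$$u=\sum_i\phi_i\mu_i,$$
where $\mu_i\in P$ and $\phi_i$ is the indicator function of a coset of $U$. Choose $c$ and $G_i$ as in $(*)$. Then choose $j$ so large that $K_j\subset U$ and $\gamma_j<|c|$.

Let $g$ run through a set of representatives for $K/K_j$. Write $\mu_i=\sum_g\mu_{i,g}$ with $\mu_{i,g}\in g\,k[[K_j]]$. By (2.1),
$$\mu_{i,g}\exp(p^nX)\equiv\exp(p^n\operatorname{Ad}(g)X)\,\mu_{i,g}\pmod{\mathfrak a_{n+j}}.$$
Sum over $g$, use $\rho(\mu_i)=0$, and take $B$-linear combinations over $X$. This gives
$$\Big\|\sum_gG_i(g)\rho(\mu_{i,g})\Big\|\le\gamma_j.$$
On the other hand,
$$c\rho(u)=\sum_{i,g}\big(c\phi_i(g)-G_i(g)\big)\rho(\mu_{i,g})+\sum_{i,g}G_i(g)\rho(\mu_{i,g}).$$
Multiply on the left by $b\in B$ and on the right by $\rho(u)^{-1}$. Constant sequences have norm at most $1$, so
$$\|bc\|\le\max\Big(\max_{i,g}\big\|b\big(c\phi_i(g)-G_i(g)\big)\big\|,\ \gamma_j\|b\|\Big).$$
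This is a relation, so it also holds for $|\cdot|$. Taking $b=1$ gives $|c|<|c|$. This contradiction proves the claim.

By [A3, Theorem A], a right ideal of $\Lambda$ is controlled by every closed subgroup that contains the intersection of the open subgroups controlling it. The intersection of our subgroups $U$ is $Z$. Hence $P=(P\cap k[[Z]])\Lambda$.

Finally, suppose that $\operatorname{Lie}K$ is simple, so that $Z=1$. For any prime $P$, the closed normal subgroup $K\cap(1+P)$ is trivial or open. In the first case $P=0$, by what we have just proved. In the second case $P=\mathfrak m$. As $\Lambda$ is noetherian, every nonzero two-sided ideal contains a power of $\mathfrak m$, and so has finite codimension.

Let $I$ be a nonzero two-sided ideal of $\mathbb Z_p[[K]][1/p]$, and put $I_0=I\cap\mathbb Z_p[[K]]$. Since $I_0$ is nonzero and $p$-saturated, its image in $\mathbb F_p[[K]]$ is nonzero, and so has finite codimension. By the topological Nakayama lemma, $\mathbb Z_p[[K]]/I_0$ is finitely generated over $\mathbb Z_p$. Thus $I$ has finite codimension. ∎

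## References

[A1] K. Ardakov, *Krull dimension of Iwasawa algebras*, J. Algebra 280 (2004).

[A2] K. Ardakov, *Prime ideals in nilpotent Iwasawa algebras*, Invent. Math. 190 (2012), 439–503.

[A3] K. Ardakov, *The controller subgroup of one-sided ideals in completed group rings*, Contemp. Math. 562 (2012).

[AB] K. Ardakov, K. A. Brown, *Ring-theoretic properties of Iwasawa algebras: a survey*, Doc. Math., Extra Vol. Coates (2006), 7–33.

[AJ] K. Ardakov, C. Johansson, *A canonical dimension estimate for non-split semisimple p-adic Lie groups*, arXiv:1506.02317.

[AW] K. Ardakov, S. Wadsley, *On irreducible representations of compact p-adic analytic groups*, Ann. of Math. 178 (2013).

[AWZ] K. Ardakov, F. Wei, J. J. Zhang, *Reflexive ideals in Iwasawa algebras*, arXiv:0710.0624.

[Be] V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, AMS, 1990.

[Bh] B. Bhatt, *Derived splinters in positive characteristic*, Compos. Math. 148 (2012).

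[DDMS] J. Dixon, M. du Sautoy, A. Mann, D. Segal, *Analytic pro-p groups*, 2nd ed., Cambridge, 1999.

[DLLM] A. Dotto, D. Le, B. V. Le Hung, S. Morra, *A note on finite length for GL₂*, arXiv:2611.20896.

[EP] M. Emerton, V. Paškūnas, *On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras*, J. Éc. polytech. Math. 7 (2020).

[FF] L. Fargues, J.-M. Fontaine, *Courbes et fibrés vectoriels en théorie de Hodge p-adique*, Astérisque 406 (2018).

[J1] A. Jones, *Completed group algebras of abelian-by-procyclic groups*, arXiv:1811.12842.

[J2] A. Jones, *A control theorem for primitive ideals in Iwasawa algebras*, J. Algebra 560 (2020), 700–724.

[Ka] I. Kaplansky, *The Weierstrass theorem in fields with valuations*, Proc. Amer. Math. Soc. 1 (1950).

[Ko] J. Kohlhaase, *Smooth duality in natural characteristic*, Adv. Math. 317 (2017).

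[M] S. Mann, *Faithfulness of generalised Verma modules for Iwasawa algebras*, J. Algebra 614 (2023), 417–457.

[SS] P. Schneider, C. Sorensen, *Duals in natural characteristic*, arXiv preprint, February 2022.

[So] R. Sorgdrager, *Gelfand–Kirillov bound for p-adic Banach representations with infinitesimal character for GL₂ and quaternion units*, arXiv:2602.08856.

[T] J. Timmins, *The canonical dimension of modules for Iwasawa algebras*, Selecta Math. 32 (2026), Paper 6.

[Z] J. Zhao, with an appendix by Y. Hu, *Ramified tori and Gelfand–Kirillov dimension of mod p representations*, arXiv:2611.04350.
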